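\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sma}{\wedge}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Si}{\Sigma^{\infty}}

\title[Finite complexes of minimal connectivity]{Finite complexes of minimal connectivity which admit a $v_n$-self-map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
Bousfield showed that a finite complex of type $n$ at a prime $p$ has no reduced mod $p$ homology below dimension $n$. In the standard examples of type $n$ complexes, the dimension of the bottom cell grows exponentially with $n$. This raises the question of how far Bousfield's bound is from the truth. We show that it is attained at every prime and every height. There is a finite complex of type $n$ whose bottom cell has dimension $n$, and it is the cofiber of a $v_{n-1}$-self-map of a space. This determines the connectivity constants of unstable chromatic localization and completes the list of nullity classes of finite $p$-torsion suspensions.
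\end{abstract}
\begin{center}Keywords: unstable homotopy, $v_n$-periodicity, finite complexes\end{center}

\section{Introduction}\label{sec:intro}

Fix a prime $p$. Write $\C_0$ for the category of finite spectra. For $n\geq1$, write $\C_n$ for the subcategory of those finite spectra whose homology is $p$-power torsion and whose Morava $K$-theory $K(n-1)_*$ vanishes. An object $T$ of $\C_n$ has \emph{type $n$} if $K(n)_*T\neq0$, where $K(0)=H\mathbb{Q}$. For $n\geq 1$, a \emph{$v_n$-self-map} of such a $T$ is a map $v:\Sigma^dT\to T$, with $d>0$ even, which induces an isomorphism on $K(n)_*$ and zero on $K(l)_*$ for all $l\neq n$. By a $v_0$-self-map we mean multiplication by a positive power of $p$. The basic facts are due to Mitchell \cite{Mit} and to Hopkins and Smith \cite{HS}.

\begin{thm}[Mitchell, Hopkins--Smith]\label{thm:HS}
Finite spectra of type $n$ exist for every $n$. Each of them has a $v_n$-self-map, and the cofiber of such a map has type $n+1$. For $n\geq 1$, any two $v_n$-self-maps of the same spectrum have a common iterate.
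\end{thm}

This is a theorem about spectra. We say that a finite pointed CW complex $A$ has type $n$ if $\Si A$ does. An \emph{unstable $v_n$-self-map} is a map of spaces $\Sigma^dA\to A$ which stabilizes to a $v_n$-self-map. We say that $A$ has its \emph{bottom cell in dimension $c$} if it is $(c-1)$-connected and $H_c(A;\Fp)\neq0$. Theorem~\ref{thm:HS} produces complexes of type $n$, and unstable self-maps, after an unspecified number of suspensions. Some suspensions are unavoidable. Using the calculation by Ravenel and Wilson \cite{RW} of the Morava $K$-theory of Eilenberg--Mac Lane spaces, Bousfield \cite{Bou82,Bou94} proved the following.

\begin{thm}[Bousfield]\label{thm:lower}
If $A$ is a finite complex of type $n$, then $\widetilde H_i(A;\Fp)=0$ for all $i<n$.
\end{thm}

For $n\geq1$, the cofiber of an unstable $v_n$-self-map has type $n+1$ and has the same lowest homology group as $A$. Hence a complex which carries such a map has no reduced mod $p$ homology below dimension $n+1$.

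The position of the bottom cell matters in unstable chromatic theory. Bousfield \cite{Bou94,Bou01} defines the unstable analogue of $L_n^f$ as nullification with respect to a finite suspension of type $n+1$. Let $d_n$ denote the least possible dimension of the bottom cell of such a suspension. This constant fixes the range in which the theory applies, and it appears again in the Lie algebra models of Heuts \cite{Heu}. Theorem~\ref{thm:lower} says that $d_n\geq n+2$. Bousfield \cite[\S9]{Bou94} also proved that the nullity class of a finite $p$-torsion suspension is determined by its type and its connectivity, but this leaves open which pairs of invariants occur.

The bound of Theorem~\ref{thm:lower} is attained for $n=1$ by $S^1\cup_pe^2$. At odd primes, Cohen and Neisendorfer \cite{CN} desuspended the Adams map to $S^2\cup_pe^3$, so the bound is also attained for $n=2$. At $p=2$ they obtained the Adams map on $S^4\cup_2e^5$. For general $n$ one has the complexes of Mitchell \cite{Mit} and of J.~Smith \cite[Appendix C]{Rav}, whose bottom cells lie in dimensions exponential in $n$. To reach the optimal range of connectivity, one can add an Eilenberg--Mac Lane space to the finite complex, as in the recent work of Barkan, Heuts and Shi \cite{BHS}. The resulting space is no longer finite. To our knowledge the following question has remained open.

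\begin{ques}\label{ques}
How low can the bottom cell of a finite complex of type $n$ be? How low can it be if the complex carries an unstable $v_n$-self-map?
\end{ques}

We answer both parts at all primes and heights.

\begin{main}
Let $p$ be a prime and let $n\geq1$.
\begin{enumerate}
\item There is a finite complex of type $n$ with bottom cell in dimension $n$.
\item There is a finite complex of type $n$ with bottom cell in dimension $n+1$ which admits an unstable $v_n$-self-map.
\end{enumerate}
\end{main}

By Theorem~\ref{thm:lower}, neither dimension can be lowered.

\begin{cor}\label{cor:nullity}
Let $n\geq1$.
\begin{enumerate}
\item A finite suspension of type $n$ with bottom cell in dimension $c$ exists if and only if $c\geq n+1$. In particular $d_n=n+2$, and the nullity classes of noncontractible finite $p$-torsion suspensions correspond bijectively to the pairs $(n,c)$ with $c>n\geq1$.
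\item For any finite suspension $W$ of type $n$, nullification with respect to $W\vee K(\Z/p,n+1)$ agrees with nullification with respect to a finite complex. It therefore commutes with filtered homotopy colimits.
\end{enumerate}
\end{cor}

Our strategy resembles that of Bhattacharya and Egger \cite{BE}, who were minimizing a different quantity, the periodicity of a stable self-map. Their idea is to treat the complex as the unknown. They pass from Moore spectra to larger complexes, with cohomology $A(2)/\!/E(Q_2)$, which are regular enough that the obstruction to a $v_2^1$-self-map is confined to one group. They then show that it vanishes by mapping to $k(2)$, where multiplication by $v_2$ is available.

Our aim is to desuspend. Our complexes $A_N$ approximate a space $X$ through dimension $N$. They are chosen to have $v_m$-self-maps whose periodicity does not grow with $N$. The homotopy fiber of $A_N\to X$ is $(N-1)$-connected, so for large $N$ a self-map of small periodicity desuspends as soon as it lifts stably to this fiber. The obstruction to lifting is confined to a range of dimensions of fixed width. It lies in the first layer of a resolution by the augmentation ideal of $\Si_+\Omega X$, which is loosely analogous to the algebraic $\mathit{tmf}$-resolution of \cite{BE}. We test it against the telescope $T(m)$, where they use $k(2)$. We do not use the particular spectra or Ext calculations of \cite{BE}.

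Besides Theorem~\ref{thm:HS}, the proof relies on Bousfield's theorem on nullification of suspensions (Theorem~\ref{thm:Bou}) and on the work of Carmeli, Schlank and Yanovski on ambidexterity (Theorem~\ref{thm:CSY}).

\subsection*{Organization of the paper}
In Section~\ref{sec:bounded} we introduce bounded spectra. We show that acyclic loop spaces of finite complexes are bounded, and that a common bound gives a common periodicity.

In Section~\ref{sec:realize} we realize these self-maps as maps of spaces and iterate their cofibers. In Section~\ref{sec:loops} we study the loop spaces of the resulting complexes.

In Section~\ref{sec:main} we combine these results to lower the bottom cell one dimension at a time, which proves the Main Theorem.

\section{Self-maps of bounded periodicity}\label{sec:bounded}

\begin{notn}
Spaces are pointed CW complexes, $S$ is the sphere spectrum and $D$ is Spanier--Whitehead duality. Ring spectra are $\mathbb{E}_1$-rings. A map of spectra or modules is \emph{$j$-connected} if its cofiber has no homotopy in degrees $\leq j$. A space is of \emph{finite type} if its homology groups are finitely generated.

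For a simply connected space $X$ we put $R_X=\Si_+\Omega X$, and we define the $R_X$-bimodule $I_X$ by the cofiber sequence
\[ I_X\longrightarrow R_X\longrightarrow S\overset{\partial}{\longrightarrow}\Sigma I_X. \]
As a spectrum, $I_X\simeq\Si\Omega X$. As a left or right $R_X$-module, $S$ has a cell structure with one free cell for each cell of $X$. We have $S\sma_{R_X}S\simeq\Si_+X$.
\end{notn}

Let $T(0)=S[1/p]$. For $m\geq 1$, let $T(m)$ be the telescope of a $v_m$-self-map. Its Bousfield class does not depend on the choice \cite{HS}. We call a spectrum \emph{$n$-acyclic} if it is $T(m)$-acyclic for all $m<n$, and we call a space $n$-acyclic if its suspension spectrum is.

The $n$-acyclic spectra are exactly those killed by the finite localization $L$ away from $\C_n$. This localization is smashing, and $LS$ is a filtered colimit of finite spectra $S_\alpha$ under $S$, where each $S\to S_\alpha$ has its cofiber in $\C_n$ \cite{Mil}.

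\begin{defn}
An \emph{$n$-exponent} is a map $u:U\to S$ of finite spectra whose cofiber lies in $\C_n$. We say that $u$ \emph{kills} a map $f$ if $u\sma f$ is null, and that it kills a spectrum if it kills the identity map. A spectrum is \emph{$n$-bounded} if some $n$-exponent kills it.
\end{defn}

For example, $p^k:S\to S$ is a $1$-exponent. An $n$-exponent is an $m$-exponent for all $m\leq n$. If $u$ kills $Y$ and has cofiber $T$, then $Y$ is a retract of $T\sma Y$. In particular, $n$-bounded spectra are $n$-acyclic. Conversely, for $T\in\C_n$ the fiber of the unit $S\to DT\sma T$ is an $n$-exponent which kills every retract of every spectrum $T\sma Y$.

\begin{lem}\label{lem:compact}
Let $R$ be a ring spectrum and let $f:P\to Y$ be a map of $R$-modules, where $P$ is a finite cell module and $Y$ is $n$-acyclic. Then some $n$-exponent kills $f$ as a map of $R$-modules.
\end{lem}

\begin{proof}
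We have $LS\sma Y\simeq0$, and $P$ is compact. Hence $P\to Y\to S_\alpha\sma Y$ is null for some $\alpha$. By adjunction, the $n$-exponent $DS_\alpha\to S$ kills $f$.
\end{proof}

This gives a supply of infinite complexes which are bounded.

\begin{prop}\label{prop:loopbounded}
Let $V$ be a simply connected finite complex. If $\Omega V$ is $n$-acyclic, then $\Si\Omega V$ is $n$-bounded.
\end{prop}

\begin{proof}
Since $V$ is finite, $S$ is a finite cell $R_V$-module, and so is $I_V$. Apply Lemma~\ref{lem:compact} to the identity map of $I_V$.
\end{proof}

Next we construct self-maps whose degree depends only on an exponent.

\begin{notn}\label{notn:T}
Let $u$ be an $m$-exponent whose cofiber $\eta:S\to T$ has type $m$. Choose a $v_m$-self-map $v:\Sigma^eT\to T$. Both $v\sma T$ and $T\sma v$ are $v_m$-self-maps of $T\sma T$. By Theorem~\ref{thm:HS} we may replace $v$ by an iterate and assume that
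\begin{equation}\label{eqn:central}
v\sma T=T\sma v .
\end{equation}
When $m=0$ we take $U=0$, $T=S$, $e=0$ and $v=p$.
\end{notn}

\begin{lem}\label{lem:uniform}
Let $F$ be a finite spectrum of type $m$ killed by $u$, and let $r:T\sma F\to F$ be a retraction of $\eta\sma F$. For every $k\geq1$ the composite
\[ w_k:\ \Sigma^{ke}F\xrightarrow{\ \eta\sma F\ }\Sigma^{ke}T\sma F\xrightarrow{\ v^k\sma F\ }T\sma F\xrightarrow{\ r\ }F \]
is a $v_m$-self-map. Its cofiber is killed by an $(m+1)$-exponent which depends only on $T$, $v$ and $k$.
\end{lem}

\begin{proof}
We first show that $v\sma F$ commutes with every self-map $g$ of $T\sma F$. The map $T\sma g$ commutes with $v\sma T\sma F$, which equals $T\sma v\sma F$ by \eqref{eqn:central}. So the commutator $h$ of $g$ and $v\sma F$ satisfies $T\sma h=0$. It follows that $(\eta\sma T\sma F)\circ h=0$. But $\eta\sma T\sma F$ is a split monomorphism, because $u$ kills $T\sma F$. Thus $h=0$.

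Take $g$ to be the idempotent $(\eta\sma F)\circ r$. We see that $v^k\sma F$ is the wedge of $w_k$ with a self-map of the complementary summand. Hence $w_k$ is a $v_m$-self-map, and its cofiber is a retract of $C(v^k)\sma F$. Since $C(v^k)$ lies in $\C_{m+1}$, the fiber of $S\to DC(v^k)\sma C(v^k)$ is an exponent of the required kind.
\end{proof}

\section{An unstable realization theorem}\label{sec:realize}

We now give conditions under which the self-maps of Lemma~\ref{lem:uniform} come from maps of spaces. Throughout this section $X$ is a simply connected space of finite type.

\begin{defn}\label{defn:approx}
An \emph{approximation of type $m$} to $X$ is a sequence of $N$-connected maps $A_N\to X$, defined for all large $N$, such that
\begin{itemize}
\item each $A_N$ is a finite complex of type $m$,
\item $\dim A_N\leq N+b$ for a constant $b\geq0$ independent of $N$, and
\item a single $m$-exponent kills all of the spectra $\Si A_N$.
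\end{itemize}
\end{defn}

Every such $X$ has an approximation of type $0$. Choose a cell structure with finite skeleta, and take $A_N=X^{(N)}\vee S^{N+1}$, with the sphere mapping trivially.

\begin{defn}
We say that $X$ is \emph{$m$-split} if the composite
\[ S\overset{\partial}{\longrightarrow}\Sigma I_X\longrightarrow\Sigma L_{T(m)}I_X \]
is null as a map of right $R_X$-modules.
\end{defn}

Our examples of split spaces come from the following results \cite[Theorems A and E]{CSY}.

\begin{thm}[Carmeli--Schlank--Yanovski]\label{thm:CSY}
Let $\pi$ be a finite abelian $p$-group and let $m\geq1$.
\begin{enumerate}
\item The space $K(\pi,j)$ is $T(m)$-acyclic for all $j>m$.
\item For every local system of $T(m)$-local spectra on $K(\pi,j)$, the limit is equivalent to the $T(m)$-localization of the colimit.
\end{enumerate}
\end{thm}

Part (1) also holds for $m=0$, since $\widetilde H_*(K(\pi,j))$ is $p$-power torsion.

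\begin{lem}\label{lem:split}
\begin{enumerate}
\item If $\pi$ is a finite abelian $p$-group, $j\geq2$ and $j>m$, then $K(\pi,j)$ is $m$-split.
\item Let $X\to X'$ be a map of simply connected spaces such that $\Omega X\to\Omega X'$ is a $T(m)$-equivalence. If $X'$ is $m$-split, then so is $X$.
\item If $Z$ is connected and $T(m)$-acyclic, then the collapse map induces a $T(m)$-equivalence $\Omega(X\vee\Sigma Z)\to\Omega X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $B=K(\pi,j)$. If $m=0$, then $I_B[1/p]\simeq0$ and there is nothing to prove. Suppose that $m\geq1$. We regard $R_B$-modules as local systems on $B$. The spectrum of $R_B$-module maps from $S$ to $L_{T(m)}I_B$ is the limit of the local system $L_{T(m)}I_B$. By Theorem~\ref{thm:CSY} this limit is
\[ L_{T(m)}(I_B\sma_{R_B}S)\simeq L_{T(m)}\Sigma^{-1}\Si B\simeq0. \]

(2) The map $L_{T(m)}I_X\to L_{T(m)}I_{X'}$ is an equivalence of $R_X$-modules compatible with $\partial$. Restrict the nullhomotopy along $R_X\to R_{X'}$.

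(3) The collapse map has a section, and its homotopy fiber is $\Sigma Z'$, where $Z'=Z\sma(\Omega X)_+$. Hence $\Omega(X\vee\Sigma Z)\simeq\Omega X\times\Omega\Sigma Z'$. The space $Z'$ is connected and $T(m)$-acyclic. By the James splitting, $\Omega\Sigma Z'$ is $T(m)$-acyclic as well.
\end{proof}

\begin{thm}\label{thm:realize}
Suppose that $X$ is $m$-split and that $\Si X$ is $(m+1)$-bounded. Let $\{A_N\}$ be an approximation of type $m$ to $X$. Then there is an integer $d\geq0$ such that, for all large $N$, the complex $A_N$ admits an unstable $v_m$-self-map
\[ \Sigma^dA_N\longrightarrow A_N. \]
These maps can be chosen so that their cofibers form an approximation of type $m+1$ to $X\vee\Sigma^{d+1}X$.
\end{thm}

\begin{proof}
Write $R=R_X$ and $I=I_X$. Let $b$ and $u$ be the constant and the exponent of Definition~\ref{defn:approx}. The cofiber $T$ of $u$ has type exactly $m$, because $\Si A_N$ is a retract of $T\sma\Si A_N$. Choose $v:\Sigma^eT\to T$ as in Notation~\ref{notn:T}, and let $\check v:DT\to\Sigma^{-e}DT$ be its dual. Choose $t\geq0$ so that $T$ has no cells above dimension $t$.

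\medskip\noindent\emph{Step 1: The choice of periodicity.}
The spectrum $\Si X$ is a retract of $T'\sma\Si X$ for some $T'\in\C_{m+1}$. The self-map $\check v\sma T'$ is zero on every Morava $K$-theory, so it is nilpotent \cite{HS}. Hence there is a $k_1\geq1$ such that
\begin{equation}\label{eqn:k1}
\check v^{k_1}\sma\Si X=0 .
\end{equation}

Put $j=b+k_1e+t$, and let $P\to S$ be the $j$-skeleton of $S$ as a right $R$-module. It is a finite cell module, since $X$ is of finite type. Let $\partial_P:P\to\Sigma I$ be the restriction of $\partial$.

The telescope $\check v^{-1}DT$ has the Bousfield class of $T(m)$. So smashing with it turns $I\to L_{T(m)}I$ into an equivalence. Since $X$ is $m$-split, the map
\[ DT\sma P\longrightarrow\check v^{-1}DT\sma\Sigma I \]
induced by $\partial_P$ is a null map of $R$-modules. Its source is compact, so there is a $k_2\geq 1$ such that
\begin{equation}\label{eqn:k2}
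\check v^{k_2}\sma\partial_P=0
\end{equation}
as a map of right $R$-modules. We put $k=k_1+k_2$ and $d=ke$. None of these choices involves $N$.

\medskip\noindent\emph{Step 2: The obstructions.}
Fix $N$, write $A=A_N$, and let $\Phi$ be the homotopy fiber of $A\to X$. It is $(N-1)$-connected, and it has a left action of $\Omega X$ with homotopy orbit space $A$. Let $M$ be the fiber of the map of left $R$-modules $\Si_+\Phi\to S$. As a spectrum, $M\simeq\Si\Phi$, so $M$ has no homotopy below degree $N$. Applying $S\sma_R-$ to the definition of $M$ gives a cofiber sequence
\begin{equation}\label{eqn:first}
S\sma_RM\longrightarrow\Si A\longrightarrow\Si X.
\end{equation}
Applying $-\sma_RM$ to the definition of $I$ gives a second one,
\begin{equation}\label{eqn:second}
M\longrightarrow S\sma_RM\xrightarrow{\ \partial\sma_RM\ }\Sigma I\sma_RM.
\end{equation}
The composite $M\to S\sma_RM\to\Si A$ is the stabilization of $\Phi\to A$. Thus \eqref{eqn:first} and \eqref{eqn:second} contain the two obstructions to lifting a stable map from $A$ to $\Phi$.

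Let $r:T\sma\Si A\to\Si A$ be a retraction of $\eta\sma\Si A$, and let $\rho:\Si A\to DT\sma\Si A$ be its adjoint. By \eqref{eqn:k1} and \eqref{eqn:first}, the map $(\check v^{k_1}\sma1)\circ\rho$ lifts to a map
\[ \rho_1:\Si A\longrightarrow\Sigma^{-k_1e}DT\sma(S\sma_RM). \]

The module $S/P$ has cells only in dimensions $\geq j+1$. Therefore $\Sigma^{-k_1e}DT\sma(S/P\sma_RM)$ has no homotopy below degree
\[ -k_1e-t+(j+1)+N=N+b+1. \]
Since $\dim A\leq N+b$, the map $\rho_1$ factors through $\Sigma^{-k_1e}DT\sma(P\sma_RM)$. By \eqref{eqn:k2}, the composite of $(\check v^{k_2}\sma1)\circ\rho_1$ with $1\sma(\partial\sma_RM)$ is null. By \eqref{eqn:second}, we conclude that $(\check v^k\sma1)\circ\rho$ lifts to $\Sigma^{-d}DT\sma M$.

Passing to adjoints, $r\circ(v^k\sma1)$ lifts to $M$. Hence the self-map $w_k$ of Lemma~\ref{lem:uniform}, formed with $F=\Si A$, factors as
\[ \Sigma^d\Si A\longrightarrow\Si\Phi\longrightarrow\Si A. \]

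\medskip\noindent\emph{Step 3: Desuspension.}
Suppose that $N\geq b+d+2$. Then $\dim\Sigma^dA\leq2(N-1)$, while $\Phi$ is $(N-1)$-connected. By the Freudenthal suspension theorem, the first map above is the stabilization of a map of spaces $\Sigma^dA\to\Phi$. The composite
\[ w:\Sigma^dA\longrightarrow\Phi\longrightarrow A \]
is an unstable $v_m$-self-map.

\medskip\noindent\emph{Step 4: The cofibers.}
Let $C_N$ be the cofiber of $w$. It is a simply connected finite complex of type $m+1$ and of dimension at most $N+b+d+1$. By Lemma~\ref{lem:uniform}, one $(m+1)$-exponent kills all of the spectra $\Si C_N$.

Since $w$ factors through $\Phi$, the map $A\to X$ extends to a map $C_N\to X$. Pinching the cone, we obtain
\[ C_N\longrightarrow C_N\vee\Sigma^{d+1}A\longrightarrow X\vee\Sigma^{d+1}X. \]
This restricts to the given map $A\to X$. On the quotients by $A$ and by $X$ it induces, up to homotopy, the $(d+1)$-fold suspension of that map. The long exact sequences in homology and the Whitehead theorem show that it is $N$-connected.
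\end{proof}

\begin{cor}\label{cor:iterate}
Let $n\geq1$. Suppose that $\Si X$ is $n$-bounded and that $X$ is $m$-split for all $m<n$. Then there are spaces
\[ X_0=X,\qquad X_{m+1}=X_m\vee\Sigma^{e_m+1}X_m\qquad(0\leq m<n), \]
with $e_m\geq0$, which have the following properties.
\begin{enumerate}
\item Each $X_m$ has an approximation of type $m$.
\item For $m<n$, the approximation to $X_{m+1}$ consists of cofibers of unstable $v_m$-self-maps of the complexes which approximate $X_m$.
\item The collapse map induces a $T(l)$-equivalence $\Omega X_m\to\Omega X$ for all $l<n$.
\end{enumerate}
\end{cor}

\begin{proof}
Start with an approximation of type $0$ and apply Theorem~\ref{thm:realize} for $m=0,\dots,n-1$. We check that its hypotheses persist. Each $X_m$ is a finite wedge of suspensions of $X$. So it is simply connected, of finite type, and $n$-bounded. Lemma~\ref{lem:split}(3) gives (3) by induction on $m$. Lemma~\ref{lem:split}(2) then shows that $X_m$ is $l$-split for all $l<n$.
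\end{proof}

\section{Acyclicity of loop spaces}\label{sec:loops}

We will apply Corollary~\ref{cor:iterate} to $X=\Omega V$, where $V$ is finite, and then repeat the process with the resulting complex in place of $V$. This requires control of the loop space of the new complex, which does not follow from its type alone. The control comes from the fact that the exponent of an approximation is independent of $N$.

\begin{thm}\label{thm:loops}
Let $n\geq1$, and let $X$ be a simply connected space of finite type such that $\Omega X$ is $n$-acyclic. If $\{C_N\}$ is an approximation of type $n$ to $X$, then $\Omega C_N$ is $n$-acyclic for all large $N$.
\end{thm}

\begin{proof}
Let $u:U\to S$ be an $n$-exponent which kills every $\Si C_N$. Choose $a\geq0$ so that $U$ has no cells above dimension $a$.

The ring $R_X\sma R_X^{op}$ is connective with $\pi_0=\Z$, and its homotopy groups, like those of $I_X$, are finitely generated. So the bimodule $I_X$ has a cell structure with finite skeleta. Let $P_X\to I_X$ be the $a$-skeleton. By Lemma~\ref{lem:compact}, some $n$-exponent $u':U'\to S$ kills this map of bimodules. Choose $a'\geq0$ so that $U'$ has no cells above dimension $a'$.

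Fix $N\geq a+a'+3$, and write $C=C_N$, $R=R_C$ and $I=I_C$. Let $P\to I$ be the $a$-skeleton of a cell structure on the $R$-bimodule $I$. We claim that
\begin{equation}\label{eqn:claim}
u'\text{ kills }P\to I\text{ as a map of $R$-bimodules.}
\end{equation}
Indeed, the composite $P\to I\to I_X$ lifts to $P_X$, because $P_X\to I_X$ is $a$-connected. So $U'\sma P\to I\to I_X$ is null. The fiber of $I\to I_X$ has no homotopy below degree $N-1$, and $U'\sma P$ has no cells above dimension $a+a'$. This proves \eqref{eqn:claim}.

Now regard $J=\Sigma I$, the cofiber of $R\to S$, as a left $R$-module. It has a finite cell structure
\[ 0=J_{-1}\to J_0\to J_1\to\dots\to J_{\dim C}=J, \]
whose $k$-cells correspond to the $k$-cells of $C$ other than the base point. Moreover $S\sma_RJ\simeq\Si C$. Consider the cofiber sequence of left $R$-modules
\[ I\sma_RJ\longrightarrow J\longrightarrow S\sma_RJ. \]
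On the third term, $R$ acts through the augmentation. Since $u$ kills the spectrum $\Si C$, it also kills this module. Hence $u\sma J:U\sma J\to J$ lifts to $I\sma_RJ$.

For $k\geq 0$, let $f_k:J_k\to J/J_{k-1}$ be the natural map. We have shown that $u\sma f_k$ factors as
\[ U\sma J_k\longrightarrow I\sma_R(J/J_{k-1})\longrightarrow J/J_{k-1}. \]
The source has no cells above dimension $k+a$, and $(I/P)\sma_R(J/J_{k-1})$ has no homotopy below degree $k+a+1$. So the first map lifts to $P\sma_R(J/J_{k-1})$. By \eqref{eqn:claim}, the map $u'\sma u\sma f_k$ is null.

The finite localization $L$ away from $\C_n$ inverts $u$ and $u'$, so $Lf_k$ is null. In other words, $LJ_k\to LJ$ factors through $LJ_{k-1}\to LJ$. By induction on $k$, all of the maps $LJ_k\to LJ$ are null. Taking $k=\dim C$ gives $LJ\simeq0$. Since $J\simeq\Sigma\Si\Omega C$, the theorem follows.
\end{proof}

We also need to know what happens after taking loops a second time. Write $P_W$ for nullification with respect to a space $W$. The map $Y\to P_WY$ is obtained by repeatedly attaching cones on suspensions $\Sigma^iW$ with $i\geq 0$. It is therefore an equivalence in every homology theory for which $W$ is acyclic. We use the following facts; see \cite[\S3 and Theorem 7.2]{Bou94} and also \cite{Far}.

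\begin{thm}[Bousfield]\label{thm:Bou}
Let $Y$ and $W$ be connected spaces.
\begin{enumerate}
\item There is an equivalence $P_W\Omega Y\simeq\Omega P_{\Sigma W}Y$ under $\Omega Y$.
\item Suppose that $\widetilde H_*(W;\Z)$ is $p$-power torsion and that $W$ has its bottom cell in dimension $c$. Then the homotopy fiber of $P_{\Sigma^2W}Y\to P_{\Sigma W}Y$ is an Eilenberg--Mac Lane space $K(G,c+1)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:double}
Let $n\geq1$ and $c\geq2$. Let $V$ be a finite complex with bottom cell in dimension $c+1$ such that $\Omega V$ is $n$-acyclic. Then $\pi=\pi_{c+1}V$ is a nonzero finite $p$-group, and the Postnikov map $V\to K(\pi,c+1)$ induces a $T(m)$-equivalence
\[ \Omega^2V\longrightarrow K(\pi,c-1) \]
for every $m<n$.
\end{lem}

\begin{proof}
Put $W=\Omega V$. Its reduced homology is $p$-power torsion, because it is $T(0)$-acyclic. Its bottom homology group is $H_c(W)\cong\pi$, which gives the first assertion.

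By Theorem~\ref{thm:Bou}(1) we have $\Omega P_{\Sigma W}V\simeq P_WW\simeq\ast$, so $P_{\Sigma W}V$ is contractible. Theorem~\ref{thm:Bou}(2) then gives $P_{\Sigma^2W}V\simeq K(G,c+1)$. This space is built from $V$ by attaching cells of dimension at least $c+3$. So $G\cong\pi$, and $V\to P_{\Sigma^2W}V$ is the Postnikov map.

Applying Theorem~\ref{thm:Bou}(1) twice identifies $\Omega^2V\to K(\pi,c-1)$ with the nullification $\Omega^2V\to P_W\Omega^2V$. This is a $T(m)$-equivalence, because $W$ is $T(m)$-acyclic.
\end{proof}

\section{Existence of complexes of minimal connectivity}\label{sec:main}

The following proposition lowers the bottom cell by one dimension.

\begin{prop}\label{prop:descent}
Let $c\geq n\geq2$. Suppose that there is a finite complex $V$ with bottom cell in dimension $c+1$ such that $\Omega V$ is $n$-acyclic.
\begin{enumerate}
\item There is a finite complex $A$ of type $n-1$ with an unstable $v_{n-1}$-self-map, whose cofiber $C$ has type $n$, such that both $A$ and $C$ have their bottom cells in dimension $c$.
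\item If $c>n$, these can be chosen so that $\Omega C$ is $n$-acyclic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X=\Omega V$. It is simply connected and of finite type, and its bottom cell has dimension $c$. By Proposition~\ref{prop:loopbounded}, the spectrum $\Si X$ is $n$-bounded.

Let $m<n$. By Lemma~\ref{lem:double}, the Postnikov map $X\to K(\pi,c)$ induces a $T(m)$-equivalence on loop spaces. Since $c>m$, parts (1) and (2) of Lemma~\ref{lem:split} show that $X$ is $m$-split.

Thus Corollary~\ref{cor:iterate} applies. It gives an approximation $\{A_N\}$ of type $n-1$ to $X_{n-1}$, and an approximation $\{C_N\}$ of type $n$ to $X_n$. Each $C_N$ is the cofiber of an unstable $v_{n-1}$-self-map of $A_N$. Each $X_m$ is the wedge of $X$ with a $c$-connected space. So for large $N$, both $A_N$ and $C_N$ have their bottom cells in dimension $c$. This proves (1).

Suppose that $c>n$. Then $K(\pi,c-1)$ is $n$-acyclic by Theorem~\ref{thm:CSY}(1). Hence $\Omega X$ is $n$-acyclic, and so is $\Omega X_n$ by Corollary~\ref{cor:iterate}(3). By Theorem~\ref{thm:loops}, the space $\Omega C_N$ is $n$-acyclic for large $N$.
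\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix $n\geq2$. By Theorem~\ref{thm:HS} there is a finite complex $V_0$ of type $n$. After suspending, we may assume that its bottom cell lies in some dimension $c_0\geq n$. By the James splitting, $\Omega\Sigma V_0$ is $n$-acyclic. So $V=\Sigma V_0$ satisfies the hypothesis of Proposition~\ref{prop:descent} with $c=c_0$.

As long as $c>n$, part (2) of that proposition produces a complex which satisfies the same hypothesis with $c-1$ in place of $c$. By descending induction, the hypothesis holds for $c=n$.

Part (1) now gives two finite complexes with bottom cell in dimension $n$. The first has type $n-1$ and admits an unstable $v_{n-1}$-self-map. The second has type $n$. Letting $n$ vary, we obtain assertion (2) of the Main Theorem in all cases, and assertion (1) for $n\geq2$. For $n=1$, take $S^1\cup_pe^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nullity}]
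Write $\langle W\rangle$ for the nullity class of $W$. We need two results of \cite[\S9]{Bou94}. First, two noncontractible finite $p$-torsion suspensions have the same nullity class if and only if they have the same type and the same connectivity. Second, if $Y$ is a finite $p$-torsion complex with bottom cell in dimension $c$, then for every $k\geq1$
\[ \langle\Sigma Y\rangle=\langle\Sigma^kY\vee K(\Z/p,c+1)\rangle. \]

Let $C$ be a complex of type $n$ with bottom cell in dimension $n$. The suspensions $\Sigma^kC$ with $k\geq1$ realize every bottom dimension $c\geq n+1$. Theorem~\ref{thm:lower}, applied to a desuspension, excludes all the others. Together with the first result, this proves (1).

For (2), the first result gives $\langle W\rangle=\langle\Sigma^kC\rangle$ for some $k\geq1$. The second then gives
\[ \langle W\vee K(\Z/p,n+1)\rangle=\langle\Sigma C\rangle. \]
Nullification with respect to the finite complex $\Sigma C$ commutes with filtered homotopy colimits.
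\end{proof}

\begin{rem}[Size of the complexes]
The argument controls only the bottom cell. The exponents supplied by Lemma~\ref{lem:compact} come from compactness. We therefore obtain no explicit bound on the dimension of the complexes in the Main Theorem, or on the periodicity of their self-maps. In particular, we do not know whether the least connectivity and periodicity $1$ can be achieved on the same complex in general, as they are by the Adams map on $S^2\cup_pe^3$ at odd primes.
\end{rem}

\end{document}
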